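\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\mbb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\lct}{\lesssim}
\newcommand{\gct}{\gtrsim}
\newcommand{\Ent}{\mathbf H}
\newcommand{\Inf}{\mathbf I}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title{Sharp fractal restriction estimates for spheres in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be the Fourier extension operator on the unit sphere $S\subset\mbb R^n$, and let $H$ be a weight of dimension $\alpha$. We determine the optimal power of $R$ in the estimate for $E$ from $L^{q'}(S)$ to $L^q(B_R,Hdx)$, for all sufficiently large $n$, all $0<\alpha\leq n$, and all $q\geq 2+C/\sqrt n$. This gives the sharp decay of the $L^q$ spherical means of Fourier transforms of $\alpha$-dimensional measures, and shows that the lattice examples of Luc\`a--Rogers and Du are optimal for these exponents. The power is zero exactly when $\alpha\leq n/2$, and in that range we also obtain sharp global estimates. The results are false for the paraboloid. The proof reduces the problem to approximate groups, for which we prove a sharp theorem of sum-product type.
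\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be the unit sphere in $\mbb R^n$ and $\sigma$ its surface measure. The extension operator is
\[
Ef(x)=\widehat{fd\sigma}(x)=\int_S e^{-2\pi i x\cdot\xi}f(\xi)\,d\sigma(\xi).
\]
Following Shayya \cite{shayya}, we call a measurable function $H:\mbb R^n\to[0,1]$ a {\it weight of dimension} $\alpha$ if
\[
A_\alpha(H)=\sup_{x\in\mbb R^n,\ \rho\geq1}\rho^{-\alpha}\int_{B(x,\rho)}H
\]
is finite. For $q\geq2$, we ask for the least $\gamma$ such that
\begin{equation}\label{local}
\int_{B(0,R)}|Ef(x)|^qH(x)\,dx\leq C_\epsilon R^{\gamma+\epsilon}A_\alpha(H)\|f\|_{L^{q'}(S)}^q
\end{equation}
for all $\epsilon>0$, $R\geq1$, $f$ and $H$. In dual form, the question is whether
\begin{equation}\label{decay}
\int_S|\widehat\mu(R\xi)|^q\,d\sigma(\xi)\leq C_\epsilon R^{-\alpha+\gamma+\epsilon}\,\mc C_\alpha(\mu)\|\mu\|^{q-1}
\end{equation}
for positive measures $\mu$ on the unit ball, where $\mc C_\alpha(\mu)=\sup_{x,\,\rho>0}\rho^{-\alpha}\mu(B(x,\rho))$.

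For $q=2$ this is Mattila's problem \cite{mattila}, which arose from Falconer's distance problem. Mattila proved that $\gamma=\max[0,\alpha-(n-1)/2]$ is admissible, and Wolff \cite{wolff} solved the problem in the plane. After work of Erdo\u gan \cite{erdogan} and others, Du and Zhang \cite{dz} proved that $\gamma=\alpha/n$ is admissible. These bounds pass to $q>2$ by interpolation. In the other direction, there are examples based on lattice points on spheres, due to Iosevich and Rudnev \cite{ir}, Luc\`a and Rogers \cite{lr}, and Du \cite{du}. Du's examples show that $\gamma$ must be at least
\begin{equation}\label{gamma}
\gamma(\alpha)=\left\{\begin{array}{ll}
0&\mbox{if }0\leq\alpha\leq n/2,\\[1ex]
\displaystyle\max\Big[\frac{2\alpha-n}{\lceil\alpha\rceil},\ 1-\frac{n-\alpha}{\lfloor\alpha\rfloor}\Big]&\mbox{if }n/2<\alpha\leq n.
\end{array}\right.
\end{equation}
At $\alpha=n/2$, for instance, these results leave $\gamma$ anywhere between $0$ and $1/2$.

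More is known for the paraboloid. There the Du--Zhang bound is sharp for $\alpha\geq n-1$ \cite{du}, and Zhao and Zhao \cite{zz} have recently solved the problem in $\mbb R^3$. But on the paraboloid one needs $\gamma\geq(2\alpha-n+1)/(n+1)$ (see \cite{bbcrv}), which is positive at $\alpha=n/2$. So an argument that applies to all positively curved surfaces cannot reach (\ref{gamma}).

The main result of this paper is that (\ref{gamma}) is the correct answer for every $q>2$, once the dimension is large.

\begin{thm}\label{main1}
There is an absolute constant $C_0$ with the following property. Suppose $n\geq C_0$, $0<\alpha\leq n$, and $2+C_0/\sqrt n\leq q<\infty$. Then each of {\rm(\ref{local})} and {\rm(\ref{decay})} holds if and only if $\gamma\geq\gamma(\alpha)$.
\end{thm}

Thus the $L^q$ spherical means of $\widehat\mu$ decay at the best conceivable rate $R^{-\alpha/q+\epsilon}$ for all $\alpha\leq n/2$. For $n-1\leq\alpha\leq n$, the sharp exponent is $\gamma=1-(n-\alpha)/(n-1)$, compared with $1-(n-\alpha)/n$ for the paraboloid.

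We do not reach the endpoint $q=2$, and we have not tried to compute $C_0$.

\section{Results and methodology}

The main concern of \cite{shayya} is with global estimates. As in that paper, let $Q(\alpha,p)$ be the infimum of the exponents $q$ for which
\[
\int_{\mbb R^n}|Ef(x)|^qH(x)\,dx\lct A_\alpha(H)\|f\|_{L^p(S)}^q
\]
for all $f$ and $H$. For $1<p\leq2$, the results of \cite{shayya} and interpolation give $Q(\alpha,p)\leq p'$ when $\alpha<(n-1)/2$, and $Q(\alpha,p)\leq2\alpha p'/(n-1)$ when $(n-1)/2\leq\alpha\leq n/2$. Our second theorem says that the first bound persists through the whole second regime, and no further.

\begin{thm}\label{main2}
Suppose $n\geq C_0$ and $1<p\leq2-C_0/\sqrt n$. Then $Q(\alpha,p)=p'$ if $0<\alpha\leq n/2$, and $Q(\alpha,p)>p'$ if $n/2<\alpha\leq n$.
\end{thm}

Both theorems follow from a large values estimate.

\begin{thm}\label{main3}
There is an absolute constant $C$ such that the following holds for $n\geq C$. Let $\omega$ be a positive measure of mass $m>0$ on $B(0,R)$, with $\omega(B(x,\rho))\leq\rho^\alpha$ for all $x$ and all $\rho\geq1$. Then, for $0<\lambda\leq1$ and $\epsilon>0$,
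\[
\sigma\{\xi\in S:|\widehat\omega(\xi)|\geq\lambda m\}\lct R^{\gamma(\alpha)+\epsilon}\lambda^{-2-C/\sqrt n}\,m^{-1}.
\]
\end{thm}

Our model is the count of lattice points near an ellipsoid, as in \cite{bg}. There one writes the surface measure as an integral of the functions $e^{\pi i\tau|\xi|^2}$, applies Weyl differencing, and shows that few values of $\tau$ contribute. This is where we use the equation of the sphere.

We replace the lattice and its dual by a pair $(A,B)$ of approximate groups in approximate Fourier duality, with all approximations measured by a number $\delta$. The central result, Proposition \ref{sumprod}, says that the set of contributing $\tau$ then has measure at most $R^{\gamma(\alpha)+\epsilon}\delta^{-C/n}$. The factor $1/n$ in the exponent allows us to lose fixed powers of $\delta$ elsewhere, and in particular to use the Balog--Szemer\'edi--Gowers theorem. It also drives a bootstrap, which shows that a counterexample to Theorem \ref{main3} must be built from such pairs, with $\delta$ a power of $\lambda R^{-\epsilon}$.

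The proof of Proposition \ref{sumprod} combines an uncertainty principle, a commutator argument, and Mann's addition theorem applied to sets of scales. The closest precedent for the last step is \cite{zz}, where the branching of times and directions is compared by means of Macbeath's form of Mann's theorem. The commutator argument is a finite version of the high entropy method of Einsiedler and Katok \cite{ek}. The use of local entropies and subspaces at each scale follows Hochman \cite{hochman}, and the induction on scales in the uncertainty principle is of the kind used in \cite{dj}.

Throughout, $C$ denotes an absolute constant that may change from line to line. {\it It never depends on $n$.} The constants in $\lct$ and $O(\cdot)$ may depend on $n,\alpha,p,q$ and $\epsilon$. We write $e(t)=e^{2\pi it}$, and $\widetilde\mu$ for the reflection of $\mu$ in the origin. Logarithms are to base 2.

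The paper is organized as follows. Section 3 contains the examples. Section 4 collects the additive combinatorics and states Proposition \ref{sumprod}, which is proved in Sections 5 and 6. The last two sections prove the three theorems.

\section{Examples}

\subsection{The lattice examples}

We recall the construction of \cite{lr,du} and check that it applies to every $q$. For $n\geq4$, (\ref{gamma}) can be written as
\begin{equation}\label{gammak}
\gamma(\alpha)=\max_{\lfloor n/2\rfloor\leq k\leq n}\frac{(\alpha-n+\min[\alpha,k])_+}{k},
\end{equation}
where $k$ runs over integers. Suppose $\gamma=\gamma(\alpha)>0$, and let $k$ attain the maximum. By the pigeonhole principle, there is $N\sim R^{(1-\gamma)/2}$ such that $\gct N^{k-2}$ points $j\in\mbb Z^k$ have $|j|=N$. For a small constant $c$, let
\[
X=B^{n-k}(0,cR^{1/2})\times\Big(\big(N\mbb Z^k\cap B^k(0,cR)\big)+B^k(0,c)\Big).
\]
A ball of radius $1\leq\rho\leq R$ meets $X$ in measure $\lct\min[\rho,R^{1/2}]^{n-k}\max[1,\rho/N]^k$. This is $\lct\rho^\alpha$ at $\rho=1,N,R^{1/2},R$, and hence in between. So $A_\alpha(\chi_X)\lct1$.

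Let $\Omega$ be the set of $(\xi'',\xi')\in S$ with $|\xi''|\leq R^{-1/2}$ and $|\xi'-j/N|\leq1/R$ for one of the above $j$. Then $x\cdot\xi\in\mbb Z+O(c)$ on $X\times\Omega$, and
\begin{equation}\label{example}
|X|\,\sigma(\Omega)\gct R^{(n-k)/2}(R/N)^k\cdot N^{k-2}R^{-(n-k)/2}R^{1-k}\sim R^\gamma.
\end{equation}
We have $|E\chi_\Omega|\sim\sigma(\Omega)$ on $X$ and $|\widehat{\chi_X}|\sim|X|$ on $\Omega$. Taking $f=\chi_\Omega$, $H=\chi_X$ and $d\mu=R^{n-\alpha}\chi_X(Rx)dx$, we see that (\ref{local}) and (\ref{decay}) fail with any exponent below $\gamma(\alpha)$. When $\gamma(\alpha)=0$, take $X=B(0,c)$ and $\Omega=S$ instead.

\subsection{Lower bounds on $Q(\alpha,p)$}

For a pair $(X,\Omega)$ as above, the global estimate implies $|X|\sigma(\Omega)^{q/p'}\lct1$. Since $R^{-n}\lct\sigma(\Omega)\lct1$, (\ref{example}) gives $Q(\alpha,p)\geq(1+\gamma(\alpha)/n)p'>p'$ for $\alpha>n/2$.

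For arbitrary $\alpha$, let $X$ be the union of the balls $B(lv,1/10)$, $1\leq l\leq L$, where $|v|$ is very large in terms of $L$. Let $\Omega=\{\xi\in S:\mbox{dist}(v\cdot\xi,\mbb Z)\leq1/(20L)\}$. Then $A_\alpha(\chi_X)\lct1$, $\sigma(\Omega)\sim1/L$, and $|E\chi_\Omega|\sim\sigma(\Omega)$ on $X$. Hence $Q(\alpha,p)\geq p'$.

\section{Approximate groups in duality}

We use the following standard facts (see \cite[Chapters 2 and 6]{tv}), for compact sets $U,V,W\subset\mbb R^n$ of positive measure. First, $|U-V||W|\lct|U-W||W-V|$ (Ruzsa's triangle inequality). Second, $U$ is covered by $|U+V|/|V|$ translates of $V-V$ (Ruzsa's covering lemma). Third, if $|U+U|$ or $|U-U|$ is at most $L|U|$, then an iterated sum or difference of $j$ copies of $U$ has measure $\lct_jL^j|U|$ (Pl\"unnecke's inequality).

\begin{lemma}\label{bsg}
Let $\mu$ be a compactly supported probability measure, $\rho,L>0$, and $0<\delta\leq1$. Suppose
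\[
\int_{B(0,3/\rho)}|\widehat\mu|^2\leq L/\delta\qquad\mbox{and}\qquad\int_{B(0,3/\rho)}|\widehat\mu|^4\geq\delta L.
\]
Then there is a finite union $U$ of cubes of side $\rho$, each meeting the support of $\mu$, with $\mu(U)\gct\delta^C$ and $\delta^C/L\lct|U|\leq|U+U|\lct\delta^{-C}/L$.
\end{lemma}

\begin{proof}
Let $w:\mbb Z^n\to[0,1]$ list the masses of the lattice cubes of side $\rho$, and put $N=1/(\rho^nL)$. The two integrals are comparable to $\rho^{-n}\|w\|_2^2$ and $\rho^{-n}\|w*w\|_2^2$. The part of $w$ that is much larger than $\delta^{-C}/N$ is small in $\ell^1$, and the part that is much smaller than $\delta^C/N$ is small in $\ell^2$. By Young's inequality we can discard both parts and retain $\|w*w\|_2^2\gct\delta/N$. The remaining support has $\lct\delta^{-C}N$ elements and additive energy $\gct\delta^CN^3$. The Balog--Szemer\'edi--Gowers theorem \cite[Section 2.5]{tv} gives a subset with $\gct\delta^CN$ elements whose sumset has $\lct\delta^{-C}N$ elements.
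\end{proof}

For compactly supported probability measures $\mu$ and $\eta$, define
\[
D(\mu,\eta)=\mbb E\,e\big((a-a')\cdot(b-b')\big)=\int|\widehat\eta|^2\,d(\mu*\widetilde\mu),
\]
where $a,a'$ have law $\mu$, $b,b'$ have law $\eta$, and all four are independent. In this notation a set stands for its normalized Lebesgue measure, and $\tau\mu$ is the law of $\tau a$. The quantity $D$ is symmetric, and $D(\mu,\tau\eta)=D(\tau\mu,\eta)$. By Cauchy--Schwarz,
\begin{equation}\label{square}
D(\mu,\eta)^2\leq D(\mu*\widetilde\mu,\eta)\leq D(\mu,\eta).
\end{equation}
The operator $\mc F:L^2(\mu)\to L^2(\eta)$ with kernel $e(-a\cdot b)$ has Hilbert--Schmidt norm 1, and the trace of $(\mc F^*\mc F)^2$ is $D(\mu,\eta)$. Therefore
\begin{equation}\label{norm}
D(\mu,\eta)^{1/2}\leq\|\mc F\|\leq D(\mu,\eta)^{1/4}.
\end{equation}

\begin{lemma}\label{transfer}
If $\mu$ and $\mu'$ are supported in a compact set $U$, and $\mu\in L^2$, then
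\[
D(\mu,\eta)\leq\|\mu\|_2^2\,|U+U-U-U|\,D(\mu',\eta).
\]
\end{lemma}

\begin{proof}
We have $\mu*\widetilde\mu\leq\|\mu\|_2^2\,\chi_{U-U}\leq\|\mu\|_2^2\,\chi_{U+U-U-U}*\mu'*\widetilde{\mu'}$. The integral of $|\widehat\eta|^2$ against the translate of $\mu'*\widetilde{\mu'}$ by $z$ equals $\int e(z\cdot b)|\widehat{\mu'}(b)|^2d(\eta*\widetilde\eta)(b)$, which is at most $D(\mu',\eta)$.
\end{proof}

Let $A\subset B(0,10)$ be a compact set containing $0$, and let $B\subset B(0,2R)$ be a finite union of closed unit cubes. We call $(A,B)$ a {\it $\delta$-dual pair} if
\[
|A+A|\leq|A|/\delta,\qquad|B+B|\leq|B|/\delta,\qquad|A||B|\geq\delta,\qquad D(A,B)\geq\delta,
\]
and, for every $\rho\geq1$, at least $\delta|B|\rho^{-\alpha}$ balls of radius $\rho$ are needed to cover $B$.

\begin{prop}\label{sumprod}
Suppose $n\geq4$ and $(A,B)$ is a $\delta$-dual pair. Then the set
\[
T=\{\tau\in[0,R]:D(A,\tau A)\geq\delta\}
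\]
satisfies $|T|\lct R^{\gamma(\alpha)+\epsilon}\delta^{-C/n}$ for every $\epsilon>0$.
\end{prop}

The first step of the proof shows that $B$ absorbs $\tau A$ for each $\tau\in T$.

\begin{lemma}\label{absorb}
For $\tau\in T$, the set $B_\tau=B+\tau A$ has the following properties.

{\rm(i)} $|B_\tau|\lct\delta^{-C}|B|$, and $B_\tau$ meets $\lct\delta^{-C}\rho^\alpha$ lattice unit cubes in any ball of radius $\rho\geq1$.

{\rm(ii)} If $A'\subset A$ and $B'\subset B_\tau$, then the square of the norm of the Fourier transform from $L^2(A')$ to $L^2(B')$ is $\gct\delta^C|A'||B'|$.
\end{lemma}

\begin{proof}
Let $\phi_1$ and $\phi_2$ be the squared moduli of the Fourier transforms of the normalized measures on $B$ and $\tau A$. Since $D(A,B)\geq\delta$, there is $a_0$ such that $U=\{a\in A:\phi_1(a-a_0)\geq\delta/2\}$ has measure at least $\delta|A|/2$. The kernel $\phi_1(a-a')$ is a real Gram kernel of unit vectors, so $\phi_1(a-a')-\phi_1(a-a_0)\phi_1(a'-a_0)$ is positive semidefinite. So is its product with $\phi_2(a-a')$. Averaging over $a,a'\in U$ and using Lemma \ref{transfer}, we get
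\[
\frac1{|U|}\int\phi_1\phi_2\geq\mbb E\,(\phi_1\phi_2)(a-a')\geq(\delta/2)^2D(U,\tau A)\gct\delta^C.
\]
By Plancherel's theorem, $\int\phi_1\phi_2$ is at most $|B|^{-1}$ times the probability that $\tau(a-a')\in B-B$, for $a,a'$ uniform in $A$. As $|A||B|\geq\delta$, this probability is $\gct\delta^C$. Thus $\tau U'$ lies in a translate of $B-B$ for some compact $U'\subset A$ with $|U'|\gct\delta^C|A|$. By the covering lemma, $\tau A$ is covered by $\lct\delta^{-C}$ translates of $B+B-B-B$. By Pl\"unnecke's inequality,
\[
|B_\tau+B_\tau-B_\tau-B_\tau|\lct\delta^{-C}|B|.
\]

The set $B$ contains $\gct\delta|B|\rho^{-\alpha}$ points that are $3\rho$-separated. The translates of $B_\tau\cap B(z,\rho)$ by these points are disjoint subsets of $B_\tau+B$, so $|B_\tau\cap B(z,\rho)|\lct\delta^{-C}\rho^\alpha$. Since $B_\tau$ is a union of translates of a unit cube, (i) follows. Since $B\subset B_\tau$, two applications of Lemma \ref{transfer} give $D(A',B')\gct\delta^C$, and (ii) follows from (\ref{norm}).
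\end{proof}

\section{An addition theorem on the line}

The exponent $\gamma(\alpha)$ enters through the following statement.

\begin{prop}\label{line}
Let $n\geq4$, $0\leq\alpha\leq n$ and $\Delta\geq0$. Let $k:[0,1]\to\{0,\ldots,n\}$ be a step function, and $F\subset[0,1]$ a finite union of intervals. Suppose that

{\rm(i)} $k(u)+k(u')\leq n$ whenever $u+u'\in F$;

{\rm(ii)} $k(u)=0$ whenever $2u\in F$;

{\rm(iii)} $\int_0^xk\geq(n-\alpha)x-\Delta$ for $0\leq x\leq1$.

\noindent Then $|F|\leq\gamma(\alpha)+12\Delta/n$.
\end{prop}

We need the continuous form of Mann's theorem \cite{mann,macbeath}. Let $U,V\subset[0,\infty)$ be finite unions of intervals, and let $\nu,\kappa>0$ with $\nu+\kappa\leq1$. If $|U\cap[0,x]|\geq\nu x$ and $|V\cap[0,x]|\geq\kappa x$ for $0\leq x\leq l$, then $|(U+V)\cap[0,l]|\geq(\nu+\kappa)l$.

\begin{proof}[Proof of Proposition \ref{line}]
Suppose first that $\Delta=0$. We may assume $\alpha\geq n/2$ and $|F|>0$. Let $\kappa$ be the maximum of $|F\cap[0,x]|/x$ over $0<x\leq1$. It is enough to show that $\kappa\leq\gamma(\alpha)$. After restricting and rescaling, we may assume the maximum is attained at $x=1$. Then $V=1-F$ satisfies $|V\cap[0,x]|\geq\kappa x$ for $x\leq1$.

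For $1\leq i\leq n$, let $U_i=\{u\in[0,1/2]:k(u)\geq i\}$, with isolated points removed. Let $u_i=\inf U_i$, with $u_i=1/2$ if $U_i$ is empty. We claim that
\begin{equation}\label{mannuse}
|(U_i+V)\cap[u_i,1/2]|\geq|U_i|+\kappa(1/2-u_i).
\end{equation}
Consider the greatest convex minorant of $x\mapsto|U_i\cap[0,x]|$ on $[u_i,1/2]$. Its slopes are positive and increasing. By (ii), $|U_i\cap[x,1/2]|\leq(1-\kappa)(1/2-x)$, so the last slope is at most $1-\kappa$. On a linear piece $[b,b']$ of slope $\nu$, Mann's theorem therefore applies to $(U_i-b)\cap[0,\infty)$ and $V$. It gives $|(U_i+V)\cap[b,b']|\geq(\nu+\kappa)(b'-b)$. Summing over the pieces proves (\ref{mannuse}).

If $v\in U_i+V$ and $v\leq1$, then $n-k(1-v)\geq i$ by (i). So $n-k(1-v)$ is at least the number of $i$ for which $v\in U_i+V$. Integrating over $b\leq v\leq1/2$ gives
\[
n(1/2-b)-\int_{1/2}^{1-b}k\ \geq\ \int_0^{1/2}k+\kappa\sum_i(1/2-u_i)-\sum_i(b-u_i)_+.
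\]
By (iii) at $x=1-b$, it follows that
\[
\kappa\sum_i(1/2-u_i)\leq\alpha-n/2-\alpha b+\sum_i(b-u_i)_+.
\]
Take $l=\lceil\alpha\rceil$ and $b=u_l$. Since the $u_i$ increase and $\kappa\leq1$, we obtain
\[
\kappa(l/2-b)\leq\alpha-n/2-(\alpha-l+1)b.
\]
This inequality is linear in $b$, so it also holds at $b=0$ or at $b=1/2$. Hence $\kappa\leq(2\alpha-n)/l$ or $\kappa\leq1-(n-\alpha)/(l-1)$. In either case, $\kappa\leq\gamma(\alpha)$.

For general $\Delta$, let $\Phi$ be the greatest convex minorant of $x\mapsto\int_0^xk$ on $[0,1]$. Let $[b,b']$ be the intersection of $[0,1/2]$ with a linear piece of slope $c$. The case already proved applies to $k(b+\cdot)$ and $F-2b$ on $[0,2(b'-b)]$, with $n-c$ in place of $\alpha$. Summing over the pieces, we get
\[
|F|\leq2\int_0^{1/2}\gamma(n-\Phi'(u))\,du.
\]
By (\ref{gammak}), $\gamma$ is nondecreasing and $6/n$-Lipschitz. Also $\int(n-\alpha-\Phi')_+\leq\Delta$, because $\Phi$ is convex, $\Phi(0)=0$, and $\Phi(x)\geq(n-\alpha)x-\Delta$. The proposition follows.
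\end{proof}

\section{Proof of Proposition \ref{sumprod}}

We will attach a subspace $V_u$ to each scale $u$ of the set $A$. An uncertainty principle shows that $B_\tau$ fills $V_u^\perp$ at the dual scale. A commutator argument shows that it also fills $V_u$ at scale $s+u$, whenever $T$ branches at scale $s$. Comparing the two leads to the hypotheses of Proposition \ref{line}.

\subsection{An uncertainty principle}

\begin{lemma}\label{fup}
Let $\Lambda\geq2$ be a power of $2$, $A'\subset B(0,10)$, and $B'\subset\mbb R^n$. For $0\leq i<I$, let $W_i$ be a subspace, and let $Q_i$ be a box with sides $\Lambda^i$ along $W_i$ and $\Lambda^{i+1}$ along $W_i^\perp$. Suppose that

{\rm(a)} the part of $A'$ in each dyadic cube of side $\Lambda^{-i}$ lies within $O(\Lambda^{-i-1})$ of a translate of $W_i$;

{\rm(b)} each translate of $Q_i$ meets the $\Lambda^i$-neighborhood $N_i$ of $B'$ in measure $O(\eta_i|Q_i|)$.

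\noindent Then $\int_{B'}|\widehat f|^2\leq2^{O(I)}\big(\prod_i\eta_i\big)\|f\|_2^2$ for all $f$ supported in $A'$, uniformly in $\Lambda$.
\end{lemma}

\begin{proof}
Let $\omega_i(x)=\Lambda^{-in}(1+|x|/\Lambda^i)^{-2n}$ and $w_i=\chi_{N_i}*\omega_i$. Put $\Sigma_i=\sum_\theta\int|\widehat{f\chi_\theta}|^2w_i$, the sum being over dyadic cubes of side $\Lambda^{-i}$. By (a), $|\widehat{f\chi_\theta}|^2\lct|\widehat{f\chi_\theta}|^2*\psi$, where $\psi\geq0$ is $L^1$-normalized and decays rapidly away from the copy of $Q_i$ centered at $0$. By (b),
\[
\chi_{N_i}*\psi(x)\lct\eta_i\big(1+\mbox{dist}(x,B')/\Lambda^{i+1}\big)^{-2n}\lct\eta_iw_{i+1}(x).
\]
Since $\omega_i*\omega_{i+1}\lct\omega_{i+1}$, we get $w_i*\psi\lct\eta_iw_{i+1}$. Local orthogonality at scale $\Lambda^{i+1}$ now gives $\Sigma_i\lct\eta_i\Sigma_{i+1}$. Finally, $\int_{B'}|\widehat f|^2\lct\Sigma_0$ and $\Sigma_I\lct\|f\|_2^2$.
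\end{proof}

\subsection{Choosing the scales and the subspaces}

We may assume $R$ is large and $|T|\geq1$. Put
\[
r=\lfloor\log\log\log R\rfloor,\qquad K=r^4,\qquad M=\lceil K^{-1}\log R\rceil.
\]
Enlarging $R$ by a factor $R^{o(1)}$, we may assume $R=2^{KM}$. Note that $K^3=o(\log M)$. In this section, $o(\cdot)$ refers to $R\to\infty$ and is uniform in $A$, $B$ and $\delta$. For a number or vector $z$, we write $z_j$ for the lower corner of the dyadic cube of side $2^{-Kj}$ that contains $z$.

Under a probability measure $\mbb P_0$, let $t$, $a$ and $y$ be independent and uniform in $T/R$, $A$ and $B/R$. Set
\[
x=y+ta.
\]
Given $t$, the point $Rx$ lies in $B_{Rt}$ and has density at most $1/|B|$.

Let $\mc T$ be the random set of integers $0\leq s<M$ for which the observed value of $t_{s+1}$ has conditional probability at most $2^{-r^2}$ given $t_s$. The numbers $-\log\mbb P_0(t_{s+1}|t_s)$ add up to at least $\log|T|$, and each has expected excess over $K$ at most 2. So, with probability at least $1/2$,
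\begin{equation}\label{times}
\log|T|\leq K\,\#\mc T+M(r^2+4).
\end{equation}

For $0\leq k\leq n$, a {\it $k$-plate} is the $\Delta_k$-neighborhood of an affine $k$-plane, where $\Delta_k=2^{-K+(n-k)r^2}$. Put $\epsilon_k=2^{-(n+1-k)r^2}$. For each integer $0\leq u<M$ and each value of $(t,x,a_u)$, we divide the possible values of the digit $2^{Ku}(a_{u+1}-a_u)$ into groups, as follows. Take $k=0,\ldots,n-1$ in turn. As long as the unassigned values in some $k$-plate have conditional probability at least $\epsilon_k$, make them a group attached to that plate. The values left at the end form one group, attached to the $n$-plate $\mbb R^n$. There are at most $1/\epsilon_k$ groups of dimension $k$, and each meets any $(k-1)$-plate in conditional probability less than $\epsilon_{k-1}=2^{-r^2}\epsilon_k$.

Fix a $2^{-r}$-net in each Grassmannian. Let $V_u$ be a net element closest to the direction of the plate of the observed group, and let $k_u=\dim V_u$. There are $2^{O(Mr)}$ possibilities for $\mc T,V_0,\ldots,V_{M-1}$. So there is an event $G$, with $\mbb P_0(G)\geq2^{-O(Mr)}$, on which they are all constant and (\ref{times}) holds. From now on $\mc T$, $V_u$ and $k_u$ denote these constant values. Probabilities, entropies $\Ent$ and mutual informations $\Inf$ refer to $\mbb P=\mbb P_0(\cdot\,|G)$, unless we say otherwise.

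We record two consequences of the bound on $\mbb P_0(G)$. Since $\mbb P_0$ is a product measure,
\begin{equation}\label{indep}
\Inf(t;(y,a))\leq-\log\mbb P_0(G)=O(Mr).
\end{equation}
Next, suppose $(\mc F_i)$ is a filtration, and $\mc E_i\in\mc F_{i+1}$ are events with $\mbb P_0(\mc E_i|\mc F_i)=O(2^{-r^2})$. Then
\begin{equation}\label{rare}
\sum_{0\leq i<M}\mbb P(\mc E_i)=o(M).
\end{equation}
Indeed, the $\mbb P_0$-probability that at least $M/\sqrt r$ of them occur is at most $2^{O(M)-Mr^{3/2}}$, which is $o(\mbb P_0(G))$.

We also position the dyadic grid. Put $L=K^2$. Translate $B$, and with it $y$ and $x$, so that for all but $o(M^2)$ pairs $0\leq s,u<M$ the following holds:
\begin{equation}\label{boundary}
\begin{array}{l}
\mbox{outside an event of probability }2^{-K^3/2},\mbox{ both }x-ta_u\mbox{ and }y+t_sa\\
\mbox{are }10n2^{-K(s+u)}\mbox{ away from the faces of the cubes of side }2^{-K(s+u-L)}.
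\end{array}
\end{equation}
This is possible because, after a uniformly random translation of $y$ in $[0,1)^n$, the exceptional event has probability $O(2^{-K^3})$ whenever $s+u\geq L$. The translation does not affect anything done so far.

Finally, we define local entropies. Let $j$ run over the multiples of $r/K$ in $[0,M)$, and put $j^+=j+r/K$ and $u(j)=M-1-\lfloor j\rfloor$. Write $P_V$ for the orthogonal projection onto $V$. For a random vector $z$, set
\[
\pi_j(z)=\big(z_j,\ (P_{V_{u(j)}}z_{j^+})_{j^+}\big),\qquad h_j(z|\mc F)=\Ent(\pi_j(z)\,|\,z_j,\mc F).
\]
This quantity is $O(r)$, and it decreases when $\mc F$ is enlarged. It changes by $O(1)$ if we add to $z$ an $\mc F$-measurable vector, or a vector of size $O(2^{-Kj^+})$, because the old and new values of $z_j$, and of $\pi_j(z)$, then determine each other up to $O(1)$ choices. The same is true if the size bound fails on an event of probability at most $1/r$, as one sees by conditioning on that event. Define
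\[
d_u=\frac1K\sum_{j:\,u(j)=u}h_j(x|t).
\]

\subsection{Upper bounds on the local entropies}

\begin{lemma}\label{upper}
For all integers $0\leq w\leq M$,
\[
\sum_{u<w}(k_u-d_u)\geq(n-\alpha)w-CK^{-1}\log(1/\delta)-o(M).
\]
\end{lemma}

\begin{proof}
Number the groups at each stage. There are $2^{O(Mr^2)}=R^{o(1)}$ sequences of group numbers, so one of them occurs on a subset $G'\subset G$ with $\mbb P_0(G')\geq R^{-o(1)}$. By Fubini's theorem and Lemma \ref{absorb}(i), there is a value of $(t,x)$ for which the set $A'$ of those $a$ with $(t,a,x-ta)\in G'$ has
\[
|A'|\geq\delta^CR^{-o(1)}|A|.
\]
In each dyadic cube of side $2^{-Ku}$, the digits of $A'$ lie in a single plate, whose direction is within $2^{-r}$ of $V_u$. Put $\Lambda=2^r$, and match $j$ with the index $i$ for which $\Lambda^i=2^{K(M-j^+)}$. Then hypothesis (a) of Lemma \ref{fup} holds with $W_i=V_{u(j)}$ for all but $O(r)$ of the $r^3$ values of $j$ that belong to a given $u$. For the other values, we take $W_i=\mbb R^n$ and $\eta_i=1$.

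Let $\iota_j=\lceil-\log\mbb P(x_{j^+}\,|\,t,\pi_j(x))\rceil$, regarded as a function of $(t,x)$. It is a nonnegative integer of mean $O(r)$, so it has entropy $O(\log r)$. The whole sequence $\iota=(\iota_j)$ therefore has entropy $o(KM)$. Hence, with probability $1-o(1)$, both $\mbb P(\iota|t)$ and $\mbb P_0(G|t)$ are at least $R^{-o(1)}$. For such $t$ and $\iota$, the set $B'$ of points $Rx\in B_{Rt}$ that give this $\iota$ has $|B'|\geq R^{-o(1)}|B|$. On $B'$, each value of $\pi_j(x)$ is compatible with at most $2^{\iota_j}$ values of $x_{j^+}$. So hypothesis (b) holds with $\eta_i=\min[1,2^{\iota_j-(n-k_{u(j)})r}]$.

Comparing Lemma \ref{fup} with Lemma \ref{absorb}(ii), we find that
\[
\sum_j\big((n-k_{u(j)})r-\iota_j\big)_+\leq C\log(1/\delta)+o(KM)
\]
with probability $1-o(1)$. The left side is always at most $nKM$, so the same bound holds for its expectation. By the chain rule,
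\begin{align*}
\Ent(x_M|t,x_{M-w})&\geq\sum_{j\geq M-w}\big(h_j(x|t)+\mbb E\,\iota_j-1\big)\\
&\geq K\sum_{u<w}(d_u+n-k_u)-C\log(1/\delta)-o(KM).
\end{align*}
By Lemma \ref{absorb}(i), this entropy is at most $\alpha Kw+C\log(1/\delta)+O(1)$.
\end{proof}

\subsection{Lower bounds on the local entropies}

Let $\rk(V,V')$ be the number of singular values of $P_VP_{V'}$ that are at least $1/2$.

\begin{lemma}\label{lower}
Consider the triples $(s,u,u')$ with $s\in\mc T$, $0\leq u,u'<M$, and $s+u+u'\in\{M,M+1\}$. All but $o(M^2)$ of them satisfy
\[
d_{u'}\geq\rk(V_{u'},V_u)-r^{-1/2}.
\]
\end{lemma}

\begin{proof}
We say that something holds for {\it most} pairs $(s,u)$ if it fails for $o(M^2)$ of them. We need only consider $s\in\mc T$ and $k_u\geq1$. Put $z=y+t_sa$, and
\[
\theta=2^{Ks}(t_{s+K}-t_s),\qquad\xi=2^{Ku}(a_{u+K}-a_u),
\]
\[
X=2^{K(s+u)}(x-ta_u),\qquad Y=2^{K(s+u)}(z-t_sa_u).
\]
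Then
\begin{equation}\label{heis}
X=Y+\theta\xi+O(2^{-K^2}).
\end{equation}

{\it Step 1: independence.} Define
\[
\mc P_{s,u}=\big(t_s,a_u,(x-ta_u)_{s+u-L}\big),\qquad\mc L_{s,u}=\big(t_s,a_u,(y+t_sa)_{s+u-L}\big).
\]
The first family is a filtration in $s$ for fixed $u$, and the second is a filtration in $u$ for fixed $s$. Write $\mc P^+=\mc P_{s+2L,u}$ and $\mc L^+=\mc L_{s,u+2L}$. Since $\theta$ and $\xi$ have entropy $O(K^2)$, the chain rule gives
\[
\sum_s\Inf(\xi;\mc P^+|\mc P_{s,u})=O(K^4),\qquad\sum_u\Inf(\theta;\mc L^+|\mc L_{s,u})=O(K^4).
\]
So both summands are at most $M^{-1/2}$ for most pairs.

Each of $\mc P_{s,u}$ and $\mc L_{s,u}$ takes $O(1)$ values given the other. Outside the event in (\ref{boundary}), $\mc P^+$ determines $\mc L_{s,u}$ and $\mc L^+$ determines $\mc P_{s,u}$. By Fano's inequality, $\Ent(\mc L_{s,u}|\mc P^+)$ and $\Ent(\mc P_{s,u}|\mc L^+)$ are at most $2^{-K^3/3}$ for most pairs. Let $\mc Q=(\mc P_{s,u},\mc L_{s,u})$, and call its values {\it cells}. We have
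\[
\Inf(\xi;\mc P^+|\mc Q)\leq\Inf(\xi;\mc P^+|\mc P_{s,u})+\Ent(\mc L_{s,u}|\mc P^+),
\]
and similarly for $\theta$. By the inequalities of Markov and Pinsker, the following holds for most pairs, on cells of total probability $1-o(1)$. Conditionally on the cell, $\xi$ is independent of $\mc P^+$, and $\theta$ is independent of $\mc L^+$, up to $2^{-K^3/8}$ in total variation.

{\it Step 2: invariance.} Fix such a cell. Call a value of $\theta$ or $\xi$ {\it heavy} if its conditional probability in the cell is at least $2^{-2nK^2}$. The other values have total probability $O(2^{-K^2})$. Measure the distance between two laws on $\mbb R^n$ by the infimum of $\mbb E\min[1,|Z-Z'|]$ over their couplings $(Z,Z')$. Write $\approx$ when this distance is $O(2^{-K^2})$.

Let $\mu_\theta$ be the law of $X$ given $\theta$, and $\nu_\xi$ the law of $Y$ given $\xi$. Note that $\mc P^+$ determines $\theta$, and determines $X$ up to $O(2^{-K^3})$. So, for heavy $\theta$ and $\xi$, the law of $X$ given both is $\approx\mu_\theta$. In the same way, the law of $Y$ given both is $\approx\nu_\xi$. By (\ref{heis}),
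\[
\mu_\theta\approx\nu_\xi+\theta\xi,
\]
where the right side denotes a translate of $\nu_\xi$. It follows that $\nu_{\xi'}\approx\nu_\xi+\theta(\xi-\xi')$ for all heavy $\theta,\xi,\xi'$. Using two values of $\theta$, we see that $\nu_\xi\approx\nu_\xi+(\theta-\theta')(\xi-\xi')$. All the heavy $\nu_{\xi''}$ are approximately translates of $\nu_\xi$, so they have the same invariance. Averaging over $\xi''$, we find that the law $\nu$ of $Y$ in the cell satisfies
\begin{equation}\label{invariance}
\nu\approx\nu+(\theta-\theta')(\xi-\xi')\qquad\mbox{for all heavy }\theta,\theta',\xi,\xi'.
\end{equation}

{\it Step 3: there are enough heavy values.} Fix $u$, and use the filtration generated by $(y,a,t_s)$. Given these data, there are $O(1)$ possible cells. Suppose the heavy values of $\theta$ in the observed cell have diameter less than $2^{-K}$, and the observed $\theta$ is heavy. Then $t_{s+1}$ is one of $O(1)$ values determined by $(y,a,t_s)$. For $s\in\mc T$, it is also a value of conditional $\mbb P_0$-probability at most $2^{-r^2}$. So (\ref{rare}) applies. For most pairs, with probability $1-o(1)$, the cell contains heavy $\theta,\theta'$ with $|\theta-\theta'|\geq2^{-K}$.

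Now fix $s$, use the filtration generated by $(t,x,a_u)$, and write $k=k_u$. Consider the heavy values of $\xi$ whose first digit lies in the plate of the observed group. Suppose their first digits lie in a $(k-1)$-plate, chosen as a function of the cell and the group. If the observed $\xi$ is heavy, its first digit lies in that plate too. Summing over $O(1)$ cells and at most $1/\epsilon_k$ groups, this has conditional $\mbb P_0$-probability $O(\epsilon_{k-1}/\epsilon_k)=O(2^{-r^2})$. So (\ref{rare}) applies again. For most pairs, with probability $1-o(1)$, these heavy values are not all within $\Delta_{k-1}/2$ of a $(k-1)$-plane.

Choose $\xi^0,\ldots,\xi^k$ among them successively, each as far as possible from the affine span of the earlier ones. Let $V^*$ be the span of the vectors $\xi^i-\xi^0$. By this choice, every unit vector of $V^*$ is a combination of those vectors with coefficients $O(1/\Delta_{k-1})$. The $\xi^i$ lie within $O(\Delta_k)$ of the plane of the plate, so $\|P_{V^*}-P_{V_u}\|=o(1)$.

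{\it Step 4: entropy.} The vectors $(\theta-\theta')(\xi^i-\xi^0)$ have length $O(1)$. Every point of $V^*\cap B(0,2^{2K})$ is within $O(1)$ of an integer combination of them with coefficients $O(2^{4K})$. By (\ref{invariance}), translation by such a combination moves $\nu$ a distance $O(2^{4K-K^2})$.

Let $v=M-1-u'$, which is $s+u-1$ or $s+u-2$, and let $\lfloor j\rfloor=v$. Then $s+u-2\leq j<j^+\leq s+u$. Let $\zeta$ be uniform in $V^*\cap B(0,2^{-Kj})$ and independent of $z$. In our cell, $z$ and $z+\zeta$ can be coupled to within $O(2^{-Kj^+})$ outside an event of probability $1/r$. So, in this cell,
\[
h_j(z)\geq h_j(z+\zeta\,|\,z)-O(1)\geq h_j(\zeta)-O(1)\geq r\rk(V_{u'},V_u)-O(1).
\]
Averaging over the cells, we get, for most pairs,
\begin{equation}\label{cellbound}
h_j(z|t_s,a_u)\geq h_j(z|\mc Q)\geq(1-\varepsilon)\,r\rk(V_{u'},V_u)-O(1),
\end{equation}
where $\varepsilon$ is the probability of the excluded cells. We may take $\varepsilon=O(r^{-2/3})$. Indeed, the proof of (\ref{rare}) works with $Mr^{-3/4}$ in place of $M/\sqrt r$, so the sum there is $O(Mr^{-3/4})$, and the losses in Steps 1 and 2 are far smaller.

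It remains to pass from $z$ to $x$. Since $x=z+(t-t_s)a_u+O(2^{-K(s+u)})$,
\[
h_j(x|t)\geq h_j(z|t,a_u)-O(1)\geq h_j(z|t_s,a_u)-\Inf(t;z_{j^+}|z_j,t_s,a_u)-O(1).
\]
Over $\lfloor j\rfloor=v$, the mutual informations add up to $\Inf(t;z_{v+1}|z_v,t_s,a_u)$. For fixed $s$ and fixed $v-u$, the sum of these over $u$ is $O(Mr)$, by the chain rule and (\ref{indep}). So they are at most $r^2$ for most pairs. Summing (\ref{cellbound}) over $j$ and dividing by $K=r^4$ gives $d_{u'}\geq\rk(V_{u'},V_u)-O(r^{-2/3})$.
\end{proof}

\subsection{Conclusion}

Let $k^*_u=\max\big[0,\lceil k_u-d_u-r^{-1/2}\rceil\big]\leq k_u$. For the good triples of Lemma \ref{lower}, we have $k^*_{u'}\leq k_{u'}-\rk(V_{u'},V_u)$. The rank is at least $k_u+k_{u'}-n$, and it equals $k_{u'}$ when $\|P_{V_u}-P_{V_{u'}}\|\leq1/2$. Divide the Grassmannians into $O(1)$ classes of diameter at most $1/2$, and let $\mc W=(M-\mc T)\cup(M+1-\mc T)$. There are then only $o(M^2)$ solutions of $u+u'=w\in\mc W$ of each of the following $O(1)$ kinds:
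\begin{itemize}
\item $k^*_u=i$ and $k^*_{u'}=i'$, for given $i,i'$ with $i+i'>n$;
\item $k^*_u,k^*_{u'}>0$, and $V_u,V_{u'}$ lie in a given class.
\end{itemize}

Green's removal lemma \cite[Theorem 1.5]{green} states that if three subsets of an abelian group of order $N$ give $o(N^2)$ solutions of $u+u'=w$, then all solutions can be destroyed by removing $o(N)$ elements from each set. Apply it in $\mbb Z/4M\mbb Z$ to each kind. After setting $o(M)$ of the numbers $k^*_u$ to zero, and removing $o(M)$ elements from $\mc W$, there are no solutions of either kind. In particular, there are none with $u=u'$.

Let $k(u)=k^*_{\lfloor Mu\rfloor}$ on $[0,1)$, and $k(1)=0$. Let $F$ be the union of the intervals $[w/M,(w+1)/M)\subset[0,1)$ for which $w-1$ and $w$ both remain in $\mc W$. Then $|F|\geq\#\mc T/M-o(1)$, and hypotheses (i) and (ii) of Proposition \ref{line} hold. By Lemma \ref{upper}, so does (iii), with $\Delta=C\log(1/\delta)/\log R+o(1)$. That proposition and (\ref{times}) give
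\[
\log|T|\leq(\gamma(\alpha)+o(1))\log R+(C/n)\log(1/\delta),
\]
which proves Proposition \ref{sumprod}. \qed

\section{Proof of Theorem \ref{main3}}

Convolve $\omega$ with the normalized characteristic function of $B(0,1/10)$, whose Fourier transform is at least $1/2$ on $S$. After changing $\omega$, $R$ and $\lambda$ by constant factors, we may assume $d\omega=Hdx$ with $0\leq H\leq1$. Write $\gamma=\gamma(\alpha)$ and $\Omega=\{\xi\in S:|\widehat H(\xi)|\geq\lambda m\}$. We may assume that $R$ is large in terms of $n$ and $\epsilon$, and that
\begin{equation}\label{assume}
\lambda^2m\,\sigma(\Omega)\geq R^\gamma.
\end{equation}

Let $\phi$ be the normalized characteristic function of $B(0,1/(10R))$, so that $1/2\leq\widehat\phi\leq1$ on $B(0,R)$. For $\Theta\subset\Omega$ of positive measure, define
\[
\nu_\Theta=\frac{(\chi_\Theta d\sigma)*\phi}{\sigma(\Theta)},\qquad\mu_\Theta=\nu_\Theta*\widetilde{\nu_\Theta},\qquad I(\Theta)=\|\mu_\Theta\|_2^2=\int|\widehat{\nu_\Theta}|^4.
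\]
Let $g=|\widehat H|/\widehat H$ on $\Omega$, and $F_\Theta=E(g\chi_\Theta)/\sigma(\Theta)$. Then
\begin{equation}\label{corr}
|F_\Theta|\leq1,\qquad\int F_\Theta\,d\omega\geq\lambda m,
\end{equation}
and $F_\Theta\widehat\phi$ is the Fourier transform of a function bounded in modulus by $\nu_\Theta$.

We will twice use the Fej\'er kernel bound
\begin{equation}\label{fejer}
R\,\chi_{[-1/(2R),1/(2R)]}(c)\leq3\int_{-R}^R(1-|\tau|/R)\,e(\tau c)\,d\tau.
\end{equation}

\subsection{Two consequences of the equation of the sphere}

\begin{lemma}\label{energy}
$\displaystyle I(\Theta)\lct\frac1{\sigma(\Theta)}\int_0^RD(\nu_\Theta,\tau\nu_\Theta)^{1/2}\,d\tau$.
\end{lemma}

\begin{proof}
We have $I(\Theta)=\mbb E\,\nu_\Theta(\xi+h)$, where $\xi$ and $h$ are independent with densities $\nu_\Theta$ and $\mu_\Theta$. Also $\nu_\Theta\lct R/\sigma(\Theta)$. If $\xi$ and $\xi+h$ both lie in the support of $\nu_\Theta$, then $|\xi\cdot h+|h|^2/2|\leq1/(2R)$. By (\ref{fejer}), for fixed $h$ this has probability $\lct R^{-1}\int_0^R|\widehat{\nu_\Theta}(\tau h)|d\tau$. Now apply Cauchy--Schwarz in $h$.
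\end{proof}

\begin{lemma}\label{ltwo}
Let $\mu$ be a compactly supported probability measure, and let $W(x)=\int c(h)e(x\cdot h)d\mu(h)$ with $|c|\leq L$. Suppose $X\subset B(0,R)$ and $|W|\geq1$ on $X$. Then every $f$ supported in $X$ satisfies
\[
\int_S|\widehat f|^2d\sigma\lct\|f\|_2^2\int_0^R\min\big[1,L^2D(\mu,\tau\mu)^{1/4}\big]\,d\tau.
\]
\end{lemma}

\begin{proof}
Let $U_\tau$ be the unitary Fourier multiplier $e(\tau|\xi|^2/2)$. With $f_1=f/\widehat\phi$, we have $|\widehat f|^2\leq|\widehat{f_1}|^2*\phi$. By (\ref{fejer}) with $c=(|\xi|^2-1)/2$,
\[
\int_S|\widehat f|^2d\sigma\lct\int_{-R}^R|\langle U_\tau f_1,f_1\rangle|\,d\tau.
\]
Since $\|f_1/W\|_2\leq\|f_1\|_2\lct\|f\|_2$, it is enough to show that $\|\overline WU_\tau W\|\leq L^2D(\mu,\tau\mu)^{1/4}$.

Let $M_h$ be multiplication by $e(x\cdot h)$, and let $f_2,f_3$ be unit vectors. A change of variables gives
\[
\langle U_\tau M_hf_2,M_{h'}f_3\rangle=\int e(\tau|\xi+h+h'|^2/2)\,\widehat{f_2}(\xi+h')\,\overline{\widehat{f_3}(\xi+h)}\,d\xi.
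\]
Now $|\xi+h+h'|^2=|\xi+h|^2+|\xi+h'|^2-|\xi|^2+2h\cdot h'$. So the integral equals $e(\tau h\cdot h')\langle v_{h'},w_h\rangle$, for unit vectors $v_{h'}$ and $w_h$. Integrate against $c(h)\overline{c(h')}d\mu(h)d\mu(h')$, and apply the upper bound in (\ref{norm}) to Hilbert space valued functions.
\end{proof}

\subsection{Decomposition into approximate groups}

Put $\delta_0=\lambda R^{-3\epsilon}$. Call $(\Theta,\delta)$ {\it admissible} if $\Theta\subset\Omega$ and
\[
0<\delta\leq\delta_0,\qquad I(\Theta)\leq m/\delta,\qquad\sigma(\Omega\setminus\Theta)\leq\delta\sigma(\Omega).
\]
Fix an admissible pair. Since $\delta\leq R^{-3\epsilon}$, constants depending on $n$ can be absorbed into powers of $\delta$.

Let $\Theta'\subset\Theta$ have measure at least $\delta\sigma(\Omega)$. Then $I(\Theta')\leq\delta^{-5}m$. Use a weight that is supported in $B(0,3R)$, is $\sim1$ on $B(0,R)$, and has nonnegative Fourier transform. By Plancherel's theorem, (\ref{corr}) and H\"older's inequality,
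\[
\int_{B(0,3R)}|\widehat{\mu_{\Theta'}}|^4\gct\int_{B(0,R)}|F_{\Theta'}\widehat\phi|^8\gct\lambda^8m.
\]
So Lemma \ref{bsg} applies to $\mu_{\Theta'}$, with $\rho=1/R$ and $L=m$. Some translate of the resulting set has $\nu_{\Theta'}$-measure at least $\delta^C$. Remove from $\Theta'$ the points within $1/R$ of this translate.

Starting with $\Theta'=\Theta$ and repeating, we obtain disjoint sets $\Omega_1,\ldots,\Omega_J\subset\Theta$, with $J\leq\delta^{-C}$, which cover $\Theta$ up to measure $\delta\sigma(\Omega)$. Each has measure at least $\delta^C\sigma(\Omega)$. Enlarging the translates by $O(1/R)$, we also obtain compact sets $A_i\subset B(0,5)$ that contain the supports of the $\nu_{\Omega_i}$, with
\[
\delta^C/m\leq|A_i|\leq|A_i+A_i|\leq\delta^{-C}/m.
\]
Every nonempty union $\Theta'$ of the $\Omega_i$ has $I(\Theta')\leq\delta^{-C}m$.

Write $\nu_i,\mu_i,F_i$ for the objects attached to $\Omega_i$, and let
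\[
X_i=\{x\in B(0,R):|F_i(x)|\geq\lambda/2\}.
\]
By (\ref{corr}), $\omega(X_i)\geq\lambda m/2$. Join $i$ and $j$ by an edge if $\omega(X_i\cap X_j)\geq m/J^2$. For a set $\mc I$ of vertices, let $\Omega_{\mc I}$ and $X_{\mc I}$ be the corresponding unions. If no edge joins two of the disjoint sets $\mc I_1,\mc I_2,\ldots$, then
\begin{equation}\label{disjoint}
\sum_t\omega(X_{\mc I_t})\leq2m.
\end{equation}

\begin{lemma}\label{cluster}
Suppose every vertex of $\mc I$ is within distance $l\geq1$ of a vertex $i_0\in\mc I$, and let $\nu=\nu_{\Omega_{\mc I}}$. Then, for $0<b\leq1$,
\[
|\{\tau\in[0,R]:D(\nu,\tau\nu)\geq b\}|\lct R^{\gamma+\epsilon}(b\,\delta^l)^{-C/n}.
\]
\end{lemma}

\begin{proof}
Let $i$ and $j$ be adjacent, and let $U$ be the intersection of $A_i+A_i-A_i-A_i$ and $A_j+A_j-A_j-A_j$. Then
\[
\delta^Cm\leq\int|F_i\widehat\phi|^4|F_j\widehat\phi|^4\leq\int(\mu_i*\mu_i)(\mu_j*\mu_j)\leq\|\mu_i\|_2^2\|\mu_j\|_2^2|U|.
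\]
So $|U|\geq\delta^C/m$. The triangle inequality through $U$, with Pl\"unnecke's inequality, gives $|A_i-A_j|\leq\delta^{-C}/m$. Repeated use of the triangle inequality gives $|A_i-A_j|\leq\delta^{-Cl}/m$ for all $i,j\in\mc I$. Let $A$ be the difference set of $\bigcup_{i\in\mc I}A_i$. Then $|A|\geq\delta^C/m$ and $|A+A|\leq\delta^{-Cl}/m$.

Let $\eta$ be any probability measure on $X_{i_0}$. Then $\lambda^2\lct\int|F_{i_0}\widehat\phi|^2d\eta\leq\int|\widehat\eta|\,d\mu_{i_0}$, so
\begin{equation}\label{anyeta}
D(\nu_{i_0},\eta)\gct\lambda^4.
\end{equation}
Take for $\eta$ the normalized restriction of $\omega$ to $X_{i_0}$. Then $\|\eta\|_2^2\leq2/(\lambda m)$. By (\ref{anyeta}) and Cauchy--Schwarz, $\int_{B(0,3)}|\widehat\eta|^4\geq\delta^C/m$. Lemma \ref{bsg} with $\rho=1$ gives a union $B$ of unit cubes with $\eta(B)\geq\delta^C$ and $\delta^Cm\leq|B|\leq|B+B|\leq\delta^{-C}m$. Since $\omega(B)\geq\delta^Cm$, at least $\delta^Cm\rho^{-\alpha}$ balls of radius $\rho$ are needed to cover $B$.

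Apply (\ref{anyeta}) to the normalized restriction $\eta'$ of $\eta$ to $B$. By (\ref{square}), $D(\mu_{i_0},\eta')\geq\delta^C$. Lemma \ref{transfer}, used in each variable, now gives $D(A,B)\geq\delta^{Cl}$. So $(A,B)$ is a $\delta^{Cl}$-dual pair.

Finally, $\mu=\nu*\widetilde\nu$ is supported in $A$ and has $\|\mu\|_2^2\leq\delta^{-C}m$. If $D(\nu,\tau\nu)\geq b$, then $D(\mu,\tau\mu)\geq b^4$ by (\ref{square}), and so $D(A,\tau A)\geq b^4\delta^{Cl}$ by Lemma \ref{transfer}. Apply Proposition \ref{sumprod} with $b^4\delta^{Cl}$ in place of $\delta$.
\end{proof}

\subsection{The bootstrap}

We claim that there is an admissible pair with $\delta\geq\delta_0/2$. The pair $(\Omega,\delta)$ is admissible for all small $\delta$. So it is enough to show that an admissible pair with $\delta\leq\delta_0/2$ gives one with $2\delta$.

By (\ref{disjoint}), a maximal set of pairwise nonadjacent vertices has at most $4/\lambda$ elements. So the vertices can be divided into at most $4/\lambda$ sets $\mc I_t$ to which Lemma \ref{cluster} applies with $l=1$. For $n$ larger than an absolute constant, that lemma and Lemma \ref{energy} give
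\[
I(\Omega_{\mc I_t})\lct R^{\gamma+\epsilon}\delta^{-1/2}/\sigma(\Omega_{\mc I_t}).
\]
Let $\Theta^*=\bigcup_i\Omega_i$, so that $\sigma(\Omega\setminus\Theta^*)\leq2\delta\sigma(\Omega)$. By the triangle inequality in $L^4$, H\"older's inequality and (\ref{assume}),
\[
I(\Theta^*)\leq\Big(\sum_t\frac{\sigma(\Omega_{\mc I_t})}{\sigma(\Theta^*)}I(\Omega_{\mc I_t})^{1/4}\Big)^4\lct\frac{R^{\gamma+\epsilon}\delta^{-1/2}}{\lambda\,\sigma(\Omega)}\leq R^\epsilon\delta^{-1/2}m\leq\delta^{-5/6}m.
\]
So $(\Theta^*,2\delta)$ is admissible, and the claim is proved.

\subsection{Conclusion}

Fix an admissible pair with $\delta\geq\delta_0/2$, and let $l=\lceil\sqrt n\rceil$. Give the vertex $i$ the weight $\sigma(\Omega_i)$. We select sets of vertices by the usual ball-growing procedure (see \cite{ap}). In the graph induced on the remaining vertices, take a vertex of largest weight. For some $0\leq j<l$, the ball of radius $j+1$ about it has at most $J^{1/l}$ times the weight of the ball of radius $j$. Select the smaller ball, delete the larger one, and repeat. No edge joins two of the selected sets $\mc I_t$, and
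\begin{equation}\label{kept}
\sum_t\sigma(\Omega_{\mc I_t})\geq J^{-1/l}\sigma(\Omega)/2.
\end{equation}

Let $\mc I$ be one of them. The function $W=16\lambda^{-2}\sum_{i\in\mc I}|F_i\widehat\phi|^2$ is at least 1 on $X_{\mc I}$. It has the form required in Lemma \ref{ltwo}, with $\mu=\mu_{\Omega_{\mc I}}$ and $L=\delta^{-C}$. By that lemma, (\ref{square}) and Lemma \ref{cluster},
\[
\int_S|\widehat{H\chi_{X_{\mc I}}}|^2d\sigma\lct R^{\gamma+\epsilon}\delta^{-Cl/n}\,\omega(X_{\mc I}).
\]
On $B(0,R)\setminus X_{\mc I}$ we have $|F_{\Omega_{\mc I}}|\leq\lambda/2$. So (\ref{corr}) gives
\[
\frac{\lambda m}2\leq\Big|\int_{X_{\mc I}}F_{\Omega_{\mc I}}d\omega\Big|\leq\frac1{\sigma(\Omega_{\mc I})}\int_{\Omega_{\mc I}}|\widehat{H\chi_{X_{\mc I}}}|\,d\sigma.
\]
By Cauchy--Schwarz, $\lambda^2m^2\sigma(\Omega_{\mc I})\lct R^{\gamma+\epsilon}\delta^{-Cl/n}\omega(X_{\mc I})$. Summing over the selected sets, and using (\ref{disjoint}) and (\ref{kept}), we arrive at
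\[
\lambda^2m\,\sigma(\Omega)\lct R^{\gamma+\epsilon}\delta^{-Cl/n-C/l}\lct R^{\gamma+C\epsilon}\lambda^{-C/\sqrt n}.
\]
Since $\epsilon$ is arbitrary, this proves Theorem \ref{main3}. \qed

\section{Proofs of Theorems \ref{main1} and \ref{main2}}

The lower bounds in both theorems were proved in Section 3. Let $C_0$ be larger than the constant in Theorem \ref{main3}.

\begin{proof}[Proof of Theorem \ref{main1}]
Integrating Theorem \ref{main3} against $\lambda^{q-1}d\lambda$ gives
\begin{equation}\label{dual}
\int_S|\widehat{Gd\omega}|^q\,d\sigma\lct R^{\gamma(\alpha)+\epsilon}\|\omega\|^{q-1}
\end{equation}
for $G=1$. Splitting $G$ into four nonnegative parts, we get (\ref{dual}) for all $|G|\leq1$. The choice $\omega(U)=R^\alpha\mu(U/R)/\mc C_\alpha(\mu)$ proves (\ref{decay}).

For (\ref{local}), suppose $\|f\|_{q'}=1$. Let $\omega$ be the restriction of $A_\alpha(H)^{-1}Hdx$ to $\{x\in B(0,R):|Ef(x)|\geq\lambda\}$. For a suitable $|G|\leq1$,
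\[
\lambda\|\omega\|\leq\int Ef\,G\,d\omega\leq\|\widehat{Gd\omega}\|_{L^q(S)}.
\]
So $\lambda^q\|\omega\|\lct R^{\gamma(\alpha)+\epsilon}$. Since $|Ef|\lct1$ and $\|\omega\|\leq R^n$, only $O(1+\log R)$ dyadic values of $\lambda$ matter, and (\ref{local}) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We use two facts from Tao's $\epsilon$-removal argument \cite[Section 3]{tao}. A family of $N$ balls $B(x_i,R)$ is {\it sparse} if the centers are $(RN)^{C_n}$-separated, for a suitable constant $C_n$. First, for every integer $j\geq1$, a union of $N$ unit cubes is covered by $O_j(N^{1/j})$ sparse families of balls of radius $O_j(N^{O_j(1)})$. Second, let $\psi$ be a Schwartz function with $|\psi|\geq1$ on $B(0,1)$ and $\widehat\psi$ supported in $B(0,1/2)$, and put $\psi_i=\psi((\cdot-x_i)/R)$. Then, for a sparse family,
\begin{equation}\label{sparse}
\Big\|\sum_iF_i*\widehat{\psi_i}\Big\|_{L^q(S)}\lct R^{1/q}\Big(\sum_i\|F_i\|_{L^q(\mbb R^n)}^{q'}\Big)^{1/q'}
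\end{equation}
holds with $q=2$. It is trivial for $q=\infty$, so it holds for $q=p'$ by interpolation.

Suppose $\alpha\leq n/2$, $\|f\|_p=1$, and $0<\lambda\leq1$. By the Tomas--Stein theorem and interpolation, $Ef$ is bounded in some $L^{q_0}(\mbb R^n)$ with $q_0<\infty$. Also $|\nabla Ef|\lct1$. So the set $Y=\{|Ef|\geq\lambda\}$ is covered by $O(\lambda^{-O(1)})$ unit cubes. Given $\varepsilon>0$, it is therefore covered by $O_\varepsilon(\lambda^{-\varepsilon})$ sparse families, with radii $R\lct_\varepsilon\lambda^{-O_\varepsilon(1)}$.

For one such family, let $\omega_i$ be the restriction of $A_\alpha(H)^{-1}Hdx$ to $Y\cap B(x_i,R)$, and let $\omega=\sum_i\omega_i$. Given $|G|\leq1$, let $F_i$ be the Fourier transform of $G\psi_i^{-1}d\omega_i$, restricted to the $1/(2R)$-neighborhood of $S$. Then $\widehat{Gd\omega}=\sum_iF_i*\widehat{\psi_i}$ on $S$. Since $\gamma(\alpha)=0$, (\ref{dual}) on the nearby spheres gives $\|F_i\|_{p'}\lct R^{\epsilon-1/p'}\|\omega_i\|^{1/p}$. By (\ref{sparse}), for a suitable $G$,
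\[
\lambda\|\omega\|\leq\|\widehat{Gd\omega}\|_{L^{p'}(S)}\lct R^\epsilon\|\omega\|^{1/p}.
\]
Choose $\epsilon$ small in terms of $\varepsilon$, and sum over the families. This gives
\[
\int_{\{|Ef|\geq\lambda\}}H\,dx\lct_\varepsilon A_\alpha(H)\lambda^{-p'-2\varepsilon}.
\]
Since $|Ef|\lct1$, the global estimate holds for every $q>p'$.
\end{proof}

\end{document}
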